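\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\lle}{\lessapprox}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\Res}{Res}
\title[$D_4$ Quartic Fields Ordered by Conductor]{The Error Exponent $13/20$ for $D_4$ Quartic Fields Ordered by Conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

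\begin{abstract}
We count quartic $D_4$ fields of Artin conductor at most $X$ with an error of $O(X^{13/20+\epsilon})$, improving on the exponents $11/12$ of Friedrichsen and $39/44$ of Alberts and Bucur. After one averaging in $X$, the error drops to $O(X^{1/2+\epsilon})$. The main input is a mean square estimate for quadratic double Dirichlet series, which we prove with the Kuznetsov formula.
\end{abstract}

\maketitle

\section{Introduction}

Let $L$ be a quartic field whose Galois closure has group $D_4$. Its \textit{conductor} $C(L)$ is the Artin conductor of the two-dimensional irreducible representation of that group. Let $N_{D_4}(X)$ count the isomorphism classes of such fields with $C(L)\le X$. Altu\u g, Shankar, Varma, and Wilson \cite{ASVW} showed that $N_{D_4}(X)\sim c_1X\log X$, where
$$c_1=\frac38\prod_p\left(1-\frac1{p^2}-\frac2{p^3}+\frac2{p^4}\right).$$
Friedrichsen \cite{Fr} used a hyperbola method to find a secondary term $c_2X$, with an error of $O_\epsilon(X^{11/12+\epsilon})$. Alberts and Bucur \cite{AB} lowered the exponent to $39/44$ by continuing a multiple Dirichlet series.

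In this paper, we lower the exponent to $13/20$. The generating series has a pole at $3/4$, so at this accuracy the formula has further main terms.

\begin{theorem}\label{main_thm}
There are constants $c_2,c_3,c_4$ such that
$$N_{D_4}(X)=c_1X\log X+c_2X+c_3X^{3/4}\log X+c_4X^{3/4}+O_\epsilon(X^{13/20+\epsilon}).$$
The constant $c_3$ is positive and is given by \eqref{c_defn}.
\end{theorem}

One would like the error to be $O_\epsilon(X^{1/2+\epsilon})$. We do not prove this for the count itself, but we do prove it after a single averaging. Write $M(X)$ for the sum of the four main terms above.

\begin{theorem}\label{average_thm}
The series $\Phi(s)=\sum_L C(L)^{-s}$ continues meromorphically to $\re s>1/2$, where its only poles are double poles at $1$ and $3/4$. Moreover,
$$\frac1X\int_0^X\big(N_{D_4}(x)-M(x)\big)\,dx\ll_\epsilon X^{1/2+\epsilon}.$$
\end{theorem}

Both theorems come from an estimate for sums of Jacobi symbols. For an integer $m$ and an odd $n\ge1$, put
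$$\lambda(m,n)=r\leg{m/r^2}{n/r^2}\quad\text{if }\gcd(m,n)=r^2,\ r\ge1,$$
and put $\lambda(m,n)=0$ if $\gcd(m,n)$ is not a square. These are essentially the coefficients of Zagier's $L$-functions \cite{Za}. Call a pair $\bd=(d_1,d_2)$ \textit{reduced} if its entries are positive, odd, squarefree, and coprime. For such a pair and odd classes $a,b$ modulo $8$, define
$$Z_{a,b}(s,w;\bd)=\sum_{\substack{m\equiv a,\ n\equiv b\ (8)\\ d_1\mid m,\ d_2\mid n}}\frac{\lambda(m,n)}{m^sn^w},\qquad Z_{a,b}(s;\bd)=Z_{a,b}(s,s;\bd).$$
These series continue meromorphically to $\C^2$ (Lemma \ref{two_var}).

\begin{theorem}\label{mean_square}
The series $\|Z(s)\|^2=\sum_{a,b}\sum_{\bd}|Z_{a,b}(s;\bd)|^2$ converges locally uniformly for $\re s>1/2$, $s\ne 3/4,1$, and it grows at most polynomially in vertical strips there. For fixed $\sigma$ and $T\ge1$,
$$\int_{T\le|t|\le2T}\|Z(\sigma+it)\|^2\,dt\ll_{\sigma,\epsilon}\begin{cases}T^{1+\epsilon}&\text{if }13/20<\sigma\le2,\\ T^{4-4\sigma+\epsilon}&\text{if }1/2<\sigma\le13/20.\end{cases}$$
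\end{theorem}

For $\bd=(1,1)$, these are linear combinations of the series of Goldfeld and Hoffstein \cite{GH}. Blomer \cite{Bl} proved a subconvexity bound for them, and a mean square bound in which $s$ and $w$ vary independently. On the diagonal they behave like $L$-functions of degree four, so the usual mean value theorem gives a bounded mean square only for $\sigma>3/4$. Most of our work goes into passing that line, uniformly in $\bd$.

\subsection{Notation}
We write $s=\sigma+it$ and $e(x)=e^{2\pi ix}$. The Hilbert symbol over $\Q_p$ is $(A,B)_p$, and $S(m,n;c)$ is the Kloosterman sum. We often write $(m,n)$ for a greatest common divisor. The letter $\psi$ always denotes a character modulo $8$, and $\zeta^{(2)}(s)=(1-2^{-s})\zeta(s)$. The value of $\epsilon>0$ may change from line to line, and implied constants may depend on it.

\section{Setup}

It is easier to count homomorphisms than fields. Realize $D_4$ as the group of signed $2\times2$ permutation matrices. For a subgroup $G$, let $\cH_G(s)=\sum_\rho C(\rho)^{-s}$, where $\rho$ runs over continuous homomorphisms $\mathrm{Gal}(\overline\Q/\Q)\to G$ and $C(\rho)$ is the Artin conductor. An octic $D_4$ field is cut out by eight surjections, and it is the Galois closure of two isomorphism classes of quartic fields. The maximal subgroups of $D_4$ are two Klein groups $V,V'$ and a cyclic group $C_4$, any two of which meet in $\{\pm1\}$. Thus
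\begin{equation}\label{fields_homs}
4\Phi(s)=\cH_{D_4}(s)-2\cH_V(s)-\cH_{C_4}(s)+2\cH_{\{\pm1\}}(s).
\end{equation}
The last two series are sums of $\mathrm{cond}(\chi)^{-2s}$ over characters with $\chi^4=1$ or $\chi^2=1$, so they converge absolutely for $\sigma>1/2$. Also,
\begin{equation}\label{klein}
\cH_V(s)=\cH_{V'}(s)=\left(\frac{\zeta(s)}{\zeta(2s)}\cdot\frac{1+2^{-2s}+2^{1-3s}}{1+2^{-s}}\right)^2.
\end{equation}

Let $\vartheta_1,\vartheta_2$ be the characters of $D_4$ with kernels $V,V'$. We say that $\rho$ \textit{lies over} $(A,B)$ if $\vartheta_1\rho$ and $\vartheta_2\rho$ are the characters attached to $\sqrt A$ and $\sqrt B$. The class of $D_4$ as a central extension of $D_4/\{\pm1\}$ is $\vartheta_1\cup\vartheta_2$. So, over $\Q$ or $\Q_p$, such a $\rho$ exists exactly when the quaternion algebra $(A,B)$ splits, and then the characters of order dividing $2$ act simply transitively on these $\rho$. Put
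$$f_p(A,B;s)=\frac12\sum_{\rho_p}C(\rho_p)^{-s},$$
summed over homomorphisms $\mathrm{Gal}(\overline\Q_p/\Q_p)\to D_4$ lying over $(A,B)$. This is a polynomial in $p^{-s}$ with non-negative coefficients. Counting $D_4$ fields through Hilbert symbols is a familiar idea; see Hansen and Zanoli \cite{HZ}.

\begin{lemma}\label{param}
For $\sigma>1$,
$$\cH_{D_4}(s)=\sum_{\alpha,\beta\in\{\pm1,\pm2\}}\ \sum_{u,v,u',v'}\frac{f_2(A,B;s)\,(u,B)_2\,(\alpha,v')_2}{(uvu'v')^s}\leg uv\leg{u'}{v'}\prod_{p\nmid 2AB}(1+p^{-2s}).$$
Here $(u,v)$ and $(u',v')$ run over reduced pairs with $\gcd(u,u')=\gcd(v,v')=1$, and $A=\alpha uu'$, $B=\beta vv'$.
\end{lemma}

\begin{proof}
Fix squarefree integers $A,B$. Characters of $\mathrm{Gal}(\overline\Q/\Q)$ of order dividing $2$ correspond to finitely supported families of such characters of the groups $\Z_p^\times$. Each of the latter has two extensions to $\Q_p^\times/\Q_p^{\times2}$, and the conductor depends only on inertia. Hence the $\rho$ lying over $(A,B)$ contribute $\prod_pf_p(A,B;s)$. This remains true when there are none, since then $(A,B)_p=-1$ for some finite $p$.

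Let $p$ be odd. Inertia is central if $p\nmid AB$, is generated by a reflection if $p$ divides just one of $A,B$, and is generated by a rotation of order $4$ if $p$ divides both. So $f_p=1+p^{-2s}$ for $p\nmid AB$, and $f_p=(1+(A,B)_p)|AB|_p^s$ otherwise.

Expand the product of the factors $1+(A,B)_p$ as a sum over sets $\mathcal S$ of odd primes dividing $AB$. Let $u$ and $v'$ be the products of the primes of $\mathcal S$ dividing $A$ and $B$, respectively. This defines a bijection onto the quadruples in the statement. By bilinearity and reciprocity,
$$\prod_{p\in\mathcal S}(A,B)_p=(u,v')_2\leg{\beta v}{u}\leg{\alpha u'}{v'}=(u,B)_2(\alpha,v')_2\leg uv\leg{u'}{v'}.\qedhere$$
\end{proof}

Apart from the squarefree and coprimality conditions, this is a product of two of the series $Z_{a,b}$. In Section 3, we will remove those conditions and show that $\cH_{D_4}(s)\ll\|Z(s)\|^2$ for $\sigma>1/2$. In Section 4, we will turn correlations of $\lambda$ at nearby lattice points into sums of Kloosterman sums. Section 5 combines this with the quadratic large sieve to prove Theorem \ref{mean_square}, and Section 6 proves Theorems \ref{main_thm} and \ref{average_thm}.

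\section{The Double Dirichlet Series}

We begin with one variable. For odd $n\ge1$ and odd squarefree $d$, let
$$\cL_n(s;d,\psi)=\sum_{m\text{ odd},\ d\mid m}\frac{\psi(m)\lambda(m,n)}{m^s}.$$
Let $n_0$ be the squarefree part of $n$, and let $\chi_D$ be the primitive character inducing $\psi(\cdot)\leg{\cdot}{n_0}$, where $D$ is $1$ or a fundamental discriminant. With $\mathfrak a=0$ for $D>0$ and $\mathfrak a=1$ for $D<0$, put
$$\gamma_\infty(s,D)=\pi^{s-\frac12}\frac{\Gamma(\frac{1-s+\mathfrak a}2)}{\Gamma(\frac{s+\mathfrak a}2)},\qquad \gamma_2(s,D)=|D|_2^{s-\frac12}\frac{1-\chi_D(2)2^{-s}}{1-\chi_D(2)2^{s-1}}.$$
Their product depends only on $\psi$ and the class $b$ of $n$ modulo $8$, and we call it $\gamma_{\psi,b}(s)$. It is holomorphic for $\sigma<1$, and is $O((1+|t|)^{1/2-\sigma})$ in vertical strips there.

\begin{lemma}\label{one_var}
The function $\cL_n(s;d,\psi)$ is entire, except for a simple pole at $s=1$ with residue $1/(2d)$ when $\psi$ is trivial and $n$ is a square. It satisfies
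$$\cL_n(s;d,\psi)=(d^2n)^{1/2-s}\gamma_{\psi,b}(s)\cL_n(1-s;d,\psi).$$
If $f$ is odd, squarefree, and prime to $dn$, then $\cL_n(s;df,\psi)=\psi(f)\leg fnf^{-s}\cL_n(s;d,\psi)$. If $d\mid n$, then $\cL_n(s;d,\psi)$ vanishes unless $d^2\mid n$, and it is $O(n^\epsilon|L(s,\chi_D)|)$ on $\sigma=1/2$.
\end{lemma}

\begin{proof}
The coefficient $\lambda(m,n)$ is multiplicative in $m$. Let $p$ be odd, let $p^j\,\|\,n$, and put $y=p^{1-2s}$. If $p\nmid d$, the Euler factor at $p$ is that of $L(s,\chi_D)$ multiplied by
$$E_j(s)=\sum_{0\le i\le\lfloor j/2\rfloor}y^i-\chi_D(p)p^{-s}\sum_{0\le i<\lfloor j/2\rfloor}y^i.$$
If $p\mid d$, we remove the constant term of the Euler factor. This replaces $E_j$ by $\chi_D(p)p^{-s}$, $0$, or $yE_{j-2}$, according as $j=0$, $j=1$, or $j\ge2$. We have $E_j(s)=y^{\lfloor j/2\rfloor}E_j(1-s)$, and the replacements satisfy the same equation with one more factor of $y$. When $D=1$ we also have $E_j(1)=1$. All the assertions now follow from the corresponding facts for $L(s,\chi_D)$.
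\end{proof}

The next lemma follows the standard argument of \cite[\S4]{DGH} and \cite[Lemma 2]{Bl}. The polar line $s+w=3/2$ is also responsible for the transition in sums of Jacobi symbols studied in \cite{CFS,Ce}.

\begin{lemma}\label{two_var}
The function $(s-1)(w-1)(s+w-\frac32)Z_{a,b}(s,w;\bd)$ is entire, with polynomial growth in vertical strips. The poles of $Z_{a,b}(s;\bd)$ are at most simple poles at $1$ and $3/4$, and
\begin{equation}\label{residue}
\Res_{s=3/4}Z_{a,b}(s;\bd)=\frac{\zeta^{(2)}(1/2)}{64\,d_1d_2}\sum_\psi\psi(a)\gamma_{\psi,b}(3/4).
\end{equation}
The vector $Z(s;\bd)=(Z_{a,b}(s;\bd))_{a,b}$ satisfies
\begin{equation}\label{long_fe}
Z(s;\bd)=(d_1d_2)^{2-4s}\mathcal M(s)Z(1-s;\bd),
\end{equation}
where the matrix $\mathcal M(s)$ is independent of $\bd$, and is holomorphic and $O((1+|t|)^{2-4\sigma})$ in vertical strips in $\sigma\le1/2$.
\end{lemma}

\begin{proof}
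Quadratic reciprocity and Lemma \ref{one_var} give
\begin{align}
Z_{a,b}(s,w;d_1,d_2)&=(a,b)_2\,Z_{b,a}(w,s;d_2,d_1),\label{swap}\\
Z_{a,b}(s,w;\bd)&=\tfrac14d_1^{1-2s}\sum_{\psi,a'}\psi(aa')\gamma_{\psi,b}(s)Z_{a',b}(1-s,s+w-\tfrac12;\bd).\label{reflect}
\end{align}
Summing over $m$ first and using the convexity bound for $\cL_n$, we continue $(s-1)Z_{a,b}$ to the region $\re w>\max(1,\frac{3-\sigma}2,\frac32-\sigma)$. By \eqref{swap} and Bochner's tube theorem, $(s-1)(w-1)Z_{a,b}$ continues to $\re(s+w)>3/2$. Then \eqref{reflect} reaches the region $\re w>1$, $\sigma<1$. It introduces the polar line $s+w=3/2$, but not $s=0$, since there is no pole on that line for large $\re w$. The convex hull of the last two regions is $\C^2$, so a second use of Bochner's theorem finishes the continuation. Polynomial growth is preserved as in \cite[Propositions 4.6 and 4.7]{DGH}.

By Lemma \ref{one_var} and \eqref{swap}, the residue along $w=1$ is zero for $a\ne1$, and is $\zeta^{(2)}(2s)/(8d_1^{2s}d_2)$ for $a=1$. This is regular at $s=1$, so the pole of the diagonal at $1$ is at most simple. Inserting it in \eqref{reflect} gives \eqref{residue}, with a factor $1/2$ because $s+w-\frac32=2(s-\frac34)$ on the diagonal. Finally, \eqref{long_fe} comes from reflecting in the first variable, then the second, then the first. The three factors $\gamma$ are evaluated at $s$, $2s-\frac12$, and $s$.
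\end{proof}

\subsection{The Sieve}
Sieving of multiple Dirichlet series goes back to \cite{GH}; see also \cite{DW}. Here it comes down to inverting a $3\times3$ matrix at each prime.

\begin{lemma}\label{sieve}
There are functions $W(\bd,\bd';s)$ of two reduced pairs, symmetric in the pairs and holomorphic for $\sigma>1/2$, such that for $\sigma>1$
\begin{equation}\label{the_sum}
\cH_{D_4}(s)=\sum_{\alpha,\beta}\sum_{a,b,a',b'}f_2(A,B;s)(a,B)_2(\alpha,b')_2\sum_{\bd,\bd'}W(\bd,\bd';s)Z_{a,b}(s;\bd)Z_{a',b'}(s;\bd'),
\end{equation}
where $\alpha,\beta\in\{\pm1,\pm2\}$, $A=\alpha aa'$, and $B=\beta bb'$. For $\sigma\ge\frac12+\eta$ with $\eta>0$, we have $\sum_{\bd'}|W(\bd,\bd';s)|\ll_\eta1$ uniformly in $\bd$ and $s$. Moreover,
\begin{equation}\label{euler}
\sum_{\bd,\bd'}\frac{W(\bd,\bd';3/4)}{d_1d_2d_1'd_2'}=\mathcal E:=\prod_{p>2}\left(1-\frac1p\right)^4\left(1+\frac1{p^{3/2}}+\frac4{p+\sqrt p}+\frac2{(p+\sqrt p)^2}\right).
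\end{equation}
\end{lemma}

\begin{proof}
Say that a reduced pair has type $0$, $1$, or $2$ at $p$ according as $p$ divides neither entry, the first, or the second. Given a $3\times3$ matrix for each odd $p$, we evaluate it at two reduced pairs by taking the entry indexed by their types. Put $y=p^{-2s}$ and $z=p^{1-4s}$.

If $\lambda(m,n)\neq0$ with $m,n$ odd and positive, the squarefree parts of $m,n$ form a reduced pair $(u,v)\equiv(m,n)\pmod8$, and $\lambda(m,n)=\gcd(m,n)^{1/2}\leg uv$. Summing over the square parts gives
$$Z_{a,b}(s;\bd)=\sum_{(u,v)\equiv(a,b)\,(8)}\leg uv(uv)^{-s}\prod_{p>2}\Omega_p(\bd,(u,v)),$$
where the rows of $\Omega_p$ are
$$\omega_0=\frac{(1+y,1,1)}{(1-y)(1-z)},\qquad\omega_1=z\omega_0+\frac{(y,1,0)}{1-y},\qquad\omega_2=z\omega_0+\frac{(y,0,1)}{1-y}.$$
In Lemma \ref{param}, the coprimality conditions and the last product together equal $\prod_{p>2}F_p((u,v),(u',v'))$. Here
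$$F_p=\begin{pmatrix}1+y&1&1\\1&0&1\\1&1&0\end{pmatrix},\qquad\text{and}\qquad\Omega_p^{-1}=\begin{pmatrix}1+z&-1&-1\\-y-z&1&y\\-y-z&y&1\end{pmatrix}.$$
Define $W_p=(\Omega_p^{-1})^{\mathsf T}F_p\Omega_p^{-1}$ and $W=\prod_{p>2}W_p$. Since $|z|\le|y|$ for $\sigma\ge1/2$, we have
$$W_p=\mathrm{diag}(1,-1,-1)+O(p^{-2\sigma}),$$
which gives the bound for $\sum_{\bd'}|W|$. The relation $\Omega_p^{\mathsf T}W_p\Omega_p=F_p$ gives \eqref{the_sum}. The rearrangement is justified because, after taking absolute values, the local factors are $1+O(p^{-\sigma})$. For \eqref{euler}, note that at $s=3/4$ the matrix $\Omega_p^{-1}$ sends $(1,\frac1p,\frac1p)^{\mathsf T}$ to $(1-\frac1p)^2(1,\frac1{p+\sqrt p},\frac1{p+\sqrt p})^{\mathsf T}$.
\end{proof}

\section{Correlations of Jacobi Symbols}

Throughout this section, $\bd$ is a fixed reduced pair, $R=d_1d_2$, and $\Lambda=d_1\Z\times d_2\Z$. Given $M,N,T\ge1$, put
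\begin{equation}\label{parameters}
P=MN,\qquad E=\max\left(\frac MN,\frac NM\right),\qquad H=P^{3/10},\qquad K=\frac TH,\qquad\Theta=\frac{P^{1/5}}R.
\end{equation}
We write $A\lle B$ for $A\ll P^\epsilon B$. Our goal is the following estimate, whose hypotheses describe the range that simpler arguments leave open.

\begin{prop}\label{correlation}
Suppose that
\begin{equation}\label{range}
1\ll\Theta\ll K\ll R\Theta^2,\qquad E\ll\min(\Theta^2,KR).
\end{equation}
Then, for smooth $U_1,U_2$ supported in $[1/2,2]$ and any odd $a,b$,
$$\frac1T\int_{-T}^T\bigg|\sum_{\substack{(m,n)\in\Lambda\\(m,n)\equiv(a,b)\,(8)}}\lambda(m,n)U_1\Big(\frac mM\Big)U_2\Big(\frac nN\Big)(mn)^{-it}\bigg|^2dt\lle\frac{PH}R.$$
The implied constant depends on only finitely many derivatives of $U_1$ and $U_2$.
\end{prop}

We need three lemmas. The first allows a change of basis in a product of two symbols. It is in the spirit of Kubota's theorem \cite{Ku}.

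\begin{lemma}\label{invariance}
Let $\bv\equiv\bv'\pmod 8$ be distinct vectors with positive odd entries. Suppose that in some basis of $\Z^2$ they have coordinates $(x,\ell)$ and $(x',\ell)$ with $\ell\ne0$. If $\ell^\circ$ is the odd part of $|\ell|$, then
$\lambda(\bv)\lambda(\bv')=\lambda(x,\ell^\circ)\lambda(x',\ell^\circ).$
\end{lemma}

\begin{proof}
The greatest common divisor of the entries of $\bv$ is $(x,\ell^\circ)$, and likewise for $\bv'$. So we may assume that these are squares $r^2,r'^2$, and only the signs need to be compared. Write $\bv/r^2=(m_1,n_1)$, $\bv'/r'^2=(m_2,n_2)$, $x_1=x/r^2$, $x_2=x'/r'^2$, and
$$\Delta=m_1n_2-m_2n_1=\pm(x'-x)\ell/(rr')^2.$$
Applying a shear $(m,n)\mapsto(m,n+8jm)$, $j\geq0$, to $\bv$, $\bv'$, and the basis changes neither side. We may therefore assume $(n_1,\Delta)=1$, which forces $(n_2,\Delta)=(n_1,n_2)=1$. Since $n_1\equiv n_2\pmod8$, the sign on the left is
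$$\leg{m_1}{n_1}\leg{m_2}{n_2}=\leg{\Delta n_2}{n_1}\leg{-\Delta n_1}{n_2}=\leg\Delta{n_1n_2}=\prod_{\substack{p>2\\v_p(\Delta)\text{ odd}}}\leg{n_1n_2}p.$$
The sign on the right is the product of $\leg{x_1x_2}p$ over odd $p$ with $v_p(\ell)$ odd.

If $v_p(x'-x)$ is odd, then $\bv'-\bv$ has odd valuation at $p$, while $\bv$ and $\bv'$ have even valuations. These two valuations must then be equal and smaller than that of $\bv'-\bv$. Hence $(n_2,x_2)\equiv(r/r')^2(n_1,x_1)\pmod p$, and whichever factor occurs at $p$ equals $1$. If $v_p(x'-x)$ is even, a factor occurs on either side only when $v_p(\ell)$ is odd. Then $p$ divides $\ell/r^2$ and $\ell/r'^2$, so $n_i\equiv kx_i\pmod p$, where $k$ is the second entry of the first basis vector. The two factors agree.
\end{proof}

For odd $c\geq 1$, let $\varepsilon_c$ be $1$ or $i$ according as $c\equiv1$ or $3\pmod4$, and put
$$\tau_c(z)=\frac1{\varepsilon_c\sqrt c}\sum_{u\bmod c}\leg uce\Big(\frac{uz}c\Big).$$
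Note that $\tau_c(4z)=\tau_c(z)$. The link with Kloosterman sums in the next lemma is known from work on the prime geodesic theorem; compare \cite[\S2]{SY}.

\begin{lemma}\label{expansion}
Let $\ell\ge1$ be odd, and let $R_2$ be an odd squarefree divisor of both $\xi$ and $g$. Then
\begin{equation}\label{expand}
\lambda(\xi-g,\ell)\lambda(\xi+g,\ell)=\sum_{\substack{\ell=(abr)^2c\\Q\mid(\xi,g),\ (arc,R_3)=1}}\mu(a)\,ab^2\,\tau_c\Big(\frac{\xi^2-g^2}{Q^2}\Big),
\end{equation}
where $R_3=R_2/(R_2,b)$ and $Q=ab^2R_3$. Also, for odd $c$ and any integers $G,n$,
\begin{equation}\label{kloosterman}
\sum_{\eta\bmod c}\tau_c(\eta^2-4G^2)e\Big(\frac{n\eta}c\Big)=S(n^2,G^2;c).
\end{equation}
\end{lemma}

\begin{proof}
Put $x=\xi-g$ and $x'=\xi+g$. The left side of \eqref{expand} vanishes unless $(\ell,x,x')$ is a square $b^2$. Dividing $\ell,x,x'$ by $b^2$ takes out a factor $b^2$ and leaves the condition $(\ell,x,x')=1$. Under this condition the product equals $\lambda(xx',\ell)$, by multiplicativity in $\ell$. The new $x,x'$ are divisible by $R_3$, so $(\ell,R_3)=1$, and we may divide both by $R_3$. Detect what remains of the condition by summing $\mu(a)$ over $a\mid(\ell,x,x')$. For such squarefree $a$, the value $\lambda(xx',\ell)$ is $a\lambda(xx'/a^2,\ell/a^2)$ if $a^2\mid\ell$, and is zero otherwise. Finally, $\lambda(z,\ell)=\sum_{\ell=r^2c}\tau_c(z)$, as one checks at prime powers from the values of the Gauss sums in \cite[Lemma 2.3]{So}. This proves \eqref{expand}.

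For \eqref{kloosterman}, open $\tau_c$ and use $\sum_{\eta}e((u\eta^2+n\eta)/c)=\varepsilon_c\sqrt c\leg uce(-\overline{4u}\,n^2/c)$.
\end{proof}

The third lemma contains all the spectral theory that we use.

\begin{lemma}\label{spectral}
Let $q$ be squarefree, let $G\ge1$ be an integer, and let $N_1\ge1$ and $Y>0$. For each $n\le N_1$, let $\phi_n$ be smooth and supported in $[Y,8Y]$, with $\phi_n^{(j)}\ll_jY^{-j}$. Then
$$\bigg(\sum_{n\le N_1}\Big|\sum_{q\mid c}\frac{S(n^2,G^2;c)}c\phi_n\Big(\frac{4\pi nG}c\Big)\Big|^2\bigg)^{1/2}\ll\big(qGN_1(Y+Y^{-1})\big)^\epsilon N_1^{1/2}G^{1/4}(G,q)^{1/2}\big(1+Y+(Yq^2)^{-1/4}\big).$$
\end{lemma}

\begin{proof}
We omit factors $(qGN_1(Y+Y^{-1})(1+|t_F|))^\epsilon$. The Kuznetsov formula for $\Gamma_0(q)$ \cite[Theorem 1]{DI} writes the inner sum as
$$\sum_F\tilde\phi_n(t_F)\overline{a_F(n^2)}a_F(G^2)$$
plus a contribution from Eisenstein series. Here $F$ runs over orthonormal bases of Maass and holomorphic cusp forms, $t_F$ is the spectral parameter or the weight, $\tilde\phi_n$ is a Bessel transform, and $a_F$ is the Fourier coefficient with the gamma factors absorbed. We use the following facts.
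\begin{enumerate}
\item For real $t$ we have $\tilde\phi_n(t)\ll(1+Y)^{-1}(1+|t|/(1+Y))^{-A}$. For $t=i\theta$ with $0<\theta\le1/8$ we have $\tilde\phi_n(t)\ll1+Y^{-2\theta}$. The case $A=0$ is \cite[Lemma 7.1]{DI}. The general case follows by integrating by parts with Bessel's operator $(x\frac d{dx})^2+x^2$.
\item The bases can be chosen so that each newform $f$ of level $q_f\mid q$ gives rise to $O(q^\epsilon)$ forms $F$, with
$$a_F(m)\ll q^{-1/2}\sum_{l\mid(m,q/q_f)}l^{1/2}|\lambda_f(m/l)|.$$
Here $\lambda_f$ denotes the Hecke eigenvalues; see \cite[\S5]{BM} and \cite{HL}.
\item We have $\lambda_f(m)\ll m^{1/8}$ and $|\mathrm{Im}\,t_f|\le1/8$ \cite[Appendix 2]{Ki}. Also $\sum_{n\le x}|\lambda_f(n^2)|^2\ll x^{1+\epsilon}$, by the bound of Li \cite{Li} for $L(1+\epsilon,\mathrm{sym}^2f\times\mathrm{sym}^2f)$.
\item There are $O((q_1J^2)^{1+\epsilon})$ newforms of level $q_1$ with $|t_f|\le J$, for $J\ge1$. There are $O(q_1^{1-4\theta+\epsilon})$ with $|\mathrm{Im}\,t_f|\ge\theta>0$ \cite[Theorem 11.7]{Iw}.
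\item There are $O(q^\epsilon)$ cusps, and the Eisenstein coefficients at $m$ are $O((qm(1+|t|))^\epsilon)$, by the explicit formulas in \cite[\S3]{CI}.
\end{enumerate}
By (1) and (5), the Eisenstein series contribute $O(1)$ for each $n$. By (2) and (3), $a_F(G^2)\ll q^{-1/2}G^{1/4}(G,q)^{1/2}$. If $l$ is squarefree and $l\mid n^2$, write $n=ln_1n_2$ with $n_1\mid l^\infty$ and $(n_2,l)=1$. Then (3) gives
$$\sum_{n\le N_1,\ l\mid n}l\,|\lambda_f(n^2/l)|^2\ll l\sum_{n_1\mid l^\infty}(ln_1^2)^{1/4}\frac{N_1}{ln_1}\ll l^{1/4}N_1.$$
So the $\ell^2$ norm of $a_F(n^2)$ is $O(q^{-1/2}(q/q_f)^{1/8}N_1^{1/2})$. By Minkowski's inequality, (1), and (4), the cusp forms contribute at most
$$N_1^{1/2}G^{1/4}(G,q)^{1/2}\sum_{q_1\mid q}\Big(\frac{q_1}q\Big)^{7/8}\Big(1+Y+\max_{0\le\theta\le1/8}(Yq_1^2)^{-2\theta}\Big),$$
which is acceptable.
\end{proof}

\subsection{Opening the Square}
We now begin the proof of Proposition \ref{correlation}. The first step is to enlarge the integral, so that only nearby points interact. Insert a factor $(m/M)^{-iu}$ in the sum and call the result $F(t,u)$. Then $|F(t,0)|^2\ll\int_{-1}^1(|F|^2+|\partial_uF|^2)\,du$, and $\partial_uF$ is a sum of the same kind. Choose a Schwartz function $\omega\ge0$ with $\omega\ge1$ on $[-1,1]$, such that $\hat\omega(x)=\int\omega(t)e^{itx}dt$ is supported in $[-1,1]$. Integrate against $\omega(t/T)\omega(u/H)$, and sum over all $a,b$. It now suffices to show that
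\begin{equation}\label{target}
\sum_{\bv,\bv'}\lambda(\bv)\lambda(\bv')U(\bv)\overline{U(\bv')}\,\hat\omega\Big(T\log\frac{m'n'}{mn}\Big)\hat\omega\Big(H\log\frac{m'}m\Big)\lle\frac PR.
\end{equation}
Here $\bv=(m,n)$ and $\bv'=(m',n')$ run over vectors of $\Lambda$ with odd entries and $\bv\equiv\bv'\pmod8$, and $U(\bv)=U_1(m/M)U_2(n/N)$.

The number of $\bv\in\Lambda$ in the support of $U$ that are divisible by $r^2$ is $O(P(r,R)/(r^4R))$. Parallel pairs have the form $\bv=r^2\bv_0$, $\bv'=r'^2\bv_0$ with $\bv_0$ primitive and $r'\le2r$. They therefore contribute
\begin{equation}\label{diagonal}
\ll\sum_{r\ll P}r^3\cdot\frac{P(r,R)}{r^4R}\lle\frac PR.
\end{equation}

For the other pairs, write $\bv=\by-g(h,k)$ and $\bv'=\by+g(h,k)$, where $(h,k)$ is a primitive vector and $g$ is a positive multiple of $4$. Put $R_1=(d_1,h)(d_2,k)$ and $R_2=R/R_1$. Both vectors lie in $\Lambda$ exactly when $\by\in\Lambda$ and $R_2\mid g$. Choose $h',k'$ with $hk'-kh'=1$. After adding a multiple of $(h,k)$ to $(h',k')$, we may assume that $(d_1,R_2)\mid h'$ and $(d_2,R_2)\mid k'$. Write
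$$\by=\xi(h,k)+\ell(h',k').$$
Then $\ell\ne0$, and $\by\in\Lambda$ exactly when $R_1\mid\ell$ and $R_2\mid\xi$. The entries of $\by$ are odd exactly when $(\xi,\ell)$ lies in a certain class $(\xi_0,\ell_0)$ modulo $2$.

Next we describe the weight in \eqref{target}. Write $\by=(My_1,Ny_2)$, $w_1=gh/M$, and $w_2=gk/N$. Let $\delta$ be a power of $2$ with $\delta\le\max|w_i|<2\delta$. On the support of the weight, $\varphi_i=\log\frac{y_i+w_i}{y_i-w_i}$ has the sign and the order of magnitude of $w_i$, and
$$|\varphi_1|\le1/H,\qquad|\varphi_1+\varphi_2|\le1/T.$$
In particular $\delta\ll1/H$. Put
$$\kappa=1+\delta T,\qquad L=\frac{P\delta}g,\qquad\Xi=\frac g{\delta\kappa},\qquad H_1=\frac{M\delta}g,\qquad H_2=\frac{N\delta}g.$$
We claim that, for a real number $\alpha=\alpha(h,k)$, the weight equals
\begin{equation}\label{shape}
\Psi\Big(\frac{\xi+\alpha\ell}\Xi,\frac\ell L\Big),
\end{equation}
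where $\Psi$ is supported in a fixed square and has bounded derivatives of every order. Note that $\ell/L=(w_1y_2-w_2y_1)/\delta$. Let $C$ be a large constant.

\textit{Short shifts: $\delta T\le C$.} The weight has bounded derivatives in $y_1,y_2$. If $|w_1|\ge|w_2|$, take $\alpha=h'/h$. Then $\xi+\alpha\ell=gy_1/w_1$, and the claim follows. If $|w_2|>|w_1|$, take $\alpha=k'/k$.

\textit{Long shifts: $\delta T>C$.} Now $w_1w_2<0$ and $|w_1|\asymp|w_2|\asymp\delta$. Take $\alpha=\frac12(h'/h+k'/k)$, and put $B=w_2y_1+w_1y_2$. Then
$$\xi+\alpha\ell=\frac{gB}{2w_1w_2},\qquad\varphi_1+\varphi_2=2\,\mathrm{artanh}\frac B{y_1y_2+w_1w_2}.$$
So the weight is a function of $TB$ and $\ell/L$ with bounded support and bounded derivatives, and the claim follows again.

A \textit{family} will be a set of all vectors $(h,k)$ that share the values of $g,\delta,R_1,\xi_0,\ell_0$ and fall under the same case above. We treat $hk=0$ separately, and exclude it from the families. For each $g$ there are $O(P^\epsilon)$ families, and each has size
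\begin{equation}\label{family_size}
\ll\frac{H_1H_2}{R_1}=\frac{P\delta^2R_2}{g^2R}.
\end{equation}
Let $\Sigma(h,k)$ be the sum over $\xi$ and $\ell$. We will bound $\sum|\Sigma(h,k)|$, using only finitely many derivatives of $\Psi$. So, by expanding $\Psi$ in a Fourier series times a fixed cutoff, we may assume that $\Psi$ is the same throughout a family.

Apply Lemmas \ref{invariance} and \ref{expansion}, and write
$$\ell=\pm2^j(abr)^2c,\qquad G=g/(4Q),\qquad\xi=Q(c\xi_0+2\eta),$$
with $a,b,r,c$ odd and $G,\eta$ integers. Poisson summation in $\eta$ modulo $c$ and \eqref{kloosterman} give
\begin{equation}\label{poisson}
\Sigma(h,k)=\sum_{a,b}\frac{\mu(a)\Xi}{2R_3}\sum_{\pm,j,r}\sum_{n\in\Z}(-1)^{n\xi_0}e\Big(\frac{\pm n'\alpha}{2R_3}\Big)\sum_c\frac{S(n^2,G^2;c)}c\hat\Psi\Big(\frac{n'\Xi}{2R_3|\ell|},\frac\ell L\Big).
\end{equation}
Here $n'=2^jar^2n$, and $\hat\Psi$ is the Fourier transform in the first variable. The conditions of summation are $Q\mid g$, $R_1\mid abrc$, $(arc,2R_3)=1$, and $\ell\equiv\ell_0\pmod2$. There are $O(P^\epsilon)$ choices of $a,b,j$. Up to a negligible error we may assume that
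$$|n'|\le P^\epsilon N_0,\qquad N_0=R_3L/\Xi=R_3H_1H_2\kappa.$$

\subsection{The Zero Frequency and the Axes}
Consider $n=0$. We have $|S(0,G^2;c)|\le(c,G^2)$ and $r\ll L^{1/2}/b$. Also $R_1/(R_1,g)$ divides $rc$ and is prime to $G$. Since $bR_3\ge R_2$, these terms contribute
\begin{equation}\label{zero}
\lle\Xi L^{1/2}(R_1,g)/R
\end{equation}
to $\Sigma(h,k)$. By \eqref{family_size}, their total over the families with a given $\delta$ is
$$\lle\frac PR\cdot\frac{\delta(P\delta)^{1/2}}{\kappa R}\sum_g\frac{(g,R)}{g^{3/2}}\lle\frac PR\cdot\frac{P^{1/2}}{TR}=\frac PR\cdot\frac\Theta K\ll\frac PR.$$

Now suppose $h=0$; the case $k=0$ is symmetric. Then $k=\pm1$, $R_1=d_1$, $\Xi\asymp N$, and $L\asymp M$, and $g\ll N/T$ is a multiple of $d_2$. By \eqref{zero}, the terms with $n=0$ contribute $\lle(P/R)\cdot N/(TM^{1/2})$. From \eqref{range},
$$E\ll K\min(\Theta,R)\le K\Theta^{2/3}R^{1/3}\ll K^{4/3}P^{1/15},$$
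so $N/M^{1/2}\le P^{1/4}E^{3/4}\ll T$, as required. For $n\ne0$ we use Weil's bound $S(n^2,G^2;c)\lle c^{1/2}(n,G)$. The sum of $(n,G)$ over $n$ is $\lle N_0/r^2$, and the sum of $c^{-1/2}$ over $c$ is $\ll L^{1/2}/R_1$. So each $g$ contributes $\lle M^{3/2}/d_1$, and the total is $\lle(P/R)\cdot M^{1/2}/T$. This is acceptable because $M^{1/2}\le(PE)^{1/4}\ll P^{1/4}\Theta^{1/2}\ll T$.

\subsection{The Remaining Frequencies}
We sum over a family with the additive large sieve, and for this we need the spacing of the numbers $\alpha$ modulo $1$.

For long shifts, suppose that $H_1\ge H_2$; the other case is symmetric. We have $|h|\asymp H_1$, $|k|\asymp H_2$, and $\alpha=k'/k-1/(2hk)$. If $\alpha$ lies in a given arc of length $H_1^{-2}$, then $k'/k$ lies in an arc of length $O(H_2^{-2})$. This leaves $O(1)$ choices for $k$ and for $k'$ modulo $k$, and so for $h$ modulo $k$. The value of $1/(2hk)$ then confines $h$ to $O(1)$ intervals of length $O(H_2)$. Thus the arc contains $O(1)$ of the points.

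For short shifts with $\alpha=h'/h$, we have $|h|\asymp H_1$, and an arc of length $H_1^{-2}$ contains $O(1+H_2/H_1)$ of the points. The case $\alpha=k'/k$ is symmetric.

If each arc of length $\eta$ contains at most $J$ points, the large sieve constant for sums of length $N_1$ is $O(J(N_1+\eta^{-1}))$ \cite[Theorem 7.7]{IK}. Since $H_1^2+H_2^2\ll EH_1H_2$, we get in all cases
\begin{equation}\label{large_sieve}
\sum_{h,k}\Big|\sum_{|n'|\le P^\epsilon N_0}b_{n'}e\Big(\frac{n'\alpha}{2R_3}\Big)\Big|^2\lle N_0\Big(1+\frac E\kappa\Big)\sum_{n'}|b_{n'}|^2.
\end{equation}

Fix $a,b,j,r$ and the sign in \eqref{poisson}. Restrict $|\ell|$ smoothly to a dyadic range $|\ell|\asymp L'\ll L$, and restrict $n\neq0$ to a dyadic range $|n'|\asymp\nu R_3L'/\Xi$ with $\nu\lle1$. Remove the condition $(c,2R_3)=1$ by M\"obius inversion. Then $c$ runs over the multiples of a divisor $q$ of $2R$, where
$$q\ge\frac{R_1}{(R_1,abr)}\ge\frac R{ab\,(g,R)(r,R)}.$$
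We have $4\pi|n|G/c=\pi|n'|g/(R_3|\ell|)\asymp\nu\delta\kappa$, and $|n|\ll\nu N_0/(ar^2)$. Apply Lemma \ref{spectral} with $Y\asymp\nu\delta\kappa$, and use $G\le g/b^2$. The $\ell^2$ norm over $n$ of the sum over $c$ is then
$$\lle N_0^{1/2}g^{1/4}(g,R)\frac{(r,R)^{1/2}}r\,\mathcal Y,\qquad\mathcal Y=1+\delta\kappa+(\delta\kappa R^2)^{-1/4}.$$
The sum of $(r,R)^{1/2}/r$ over $r\ll P$ is $O(P^\epsilon)$. By Cauchy's inequality, \eqref{family_size}, and \eqref{large_sieve}, a family contributes
$$\lle\frac\Xi{R_3}\left(\frac{P\delta^2(g,R)}{g^2R}\right)^{1/2}N_0\Big(1+\frac E\kappa\Big)^{1/2}g^{1/4}(g,R)\,\mathcal Y=\frac{(g,R)^{3/2}}{g^{7/4}}\cdot\frac{P^{3/2}\delta^2}{R^{1/2}}\Big(1+\frac E\kappa\Big)^{1/2}\mathcal Y.$$
The first factor sums over $g$ to $O(P^\epsilon)$. The rest increases with $\delta$, so we may take $\delta\asymp1/H$ and $\kappa\asymp K$. The total is
$$\lle\frac PR\cdot\Theta^{-1/2}\Big(1+\frac EK\Big)^{1/2}\left(1+\frac KH+\Big(\frac H{KR^2}\Big)^{1/4}\right).$$
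Since $H=(R\Theta)^{3/2}$, the conditions \eqref{range} show that $K/H$ and $H/(KR^2)$ are both $O((\Theta/R)^{1/2})$. They also give $1+E/K\ll\min(\Theta,R)$. So the total is $\lle P/R$. This proves \eqref{target} and Proposition \ref{correlation}.\qed

\section{Proving Theorem \ref{mean_square}}

In this section $D_1,D_2\ge1$, we put $R=D_1D_2$, and $\sum_\bd$ runs over reduced pairs with $D_i\le d_i<2D_i$. We use Heath-Brown's large sieve \cite[Corollary 2]{HB},
\begin{equation}\label{HB}
\sum_\chi\Big|\sum_{n\le N}a_n\chi(n)\Big|^2\ll(QN)^\epsilon(Q+N)\sum_{n_1n_2=\square}|a_{n_1}a_{n_2}|,
\end{equation}
and Jutila's mean value estimate \cite{Ju},
\begin{equation}\label{Jutila}
\sum_\chi\int_{-T}^T|L(\tfrac12+it,\chi)|^2dt\ll(QT)^{1+\epsilon}.
\end{equation}
In both, $\chi$ runs over real primitive characters of conductor at most $Q$.

\begin{lemma}\label{quadratic}
Let $M,N,T\ge1$ and $|a_m(t)|\le1$. Let $U_t$ be smooth functions supported in $[1/2,2]$, with derivatives bounded uniformly in $t$. Then, with $m$ and $n$ odd,
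$$\frac1T\int_{-T}^T\sum_\bd\bigg|\sum_{\substack{m\le2M\\d_1\mid m}}a_m(t)\sum_{d_2\mid n}\frac{\psi(n)\lambda(n,m)}{n^{it}}U_t\Big(\frac nN\Big)\bigg|^2dt\ll(TMNR)^\epsilon MN\left(1+\frac MR+\frac N{RT}\right).$$
The last term may be omitted if $\int U_t(x)x^{-it}dx=0$ for all $t$.
\end{lemma}

\begin{proof}
We omit factors $(TMNR)^\epsilon$. By Mellin inversion, the sum over $n$ is
$$\frac1{2\pi i}\int_{(2)}\tilde U_t(u)N^u\cL_m(u+it;d_2,\psi)\,du.$$
Move the line to $\re u=1/2$. There is a pole only for the $O(M^{1/2}/D_1)$ square values of $m$, and its residue is $O(|\tilde U_t(1-it)|N/D_2)$. This gives the last term, and it vanishes under the stated condition.

On the new line, write $d_2=df$ with $d=(d_2,m)$. By Lemma \ref{one_var}, only $m$ divisible by $d_1d^2$ contribute, and the dependence on $f$ is through $\psi(f)\leg fmf^{-u-it}$. Apply Cauchy's inequality in $u$ and in $d\mid d_2$, and then apply \eqref{HB} to the sum over $f\ll D_2/d$. With $M_1=2M/(D_1d^2)$, the sum over $f$ is
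$$\ll\frac{Nd}{D_2}\Big(\frac{D_2}d+M_1\Big)\sum_{k\le M_1}\frac{M_1}k|L(u+it,\chi_{(d_1k)})|^2.$$
Here $k$ is odd and squarefree, and $\chi_{(n)}$ is the primitive character attached to $n$ and $\psi$ in Lemma \ref{one_var}. Sum over $d_1$ and average over $t$. By \eqref{Jutila}, the result is $\ll(1+|u|)^2MNd^{-2}(1+M/R)$. Summing over $d$ and using the rapid decay of $\tilde U_t$ finishes the proof.
\end{proof}

\subsection{The Dyadic Pieces}
Let $V$ be smooth and supported in $[1/2,2]$, with $\sum_{j\in\Z}V(x/2^j)=1$ for $x>0$. Put
$$U_t(x)=x^{-\sigma}\,\frac{(s-1)V(x)-xV'(x)}{1+|t|}.$$
This weight is chosen so that $\int U_t(x)x^{-it}dx=0$. Define
$$S(t)=\sum_{\substack{m\equiv a,\ n\equiv b\ (8)\\d_1\mid m,\ d_2\mid n}}\lambda(m,n)U_t\Big(\frac mM\Big)U_t\Big(\frac nN\Big)(mn)^{-it}.$$
Letting $M$ and $N$ run over $1,2,4,\dots$, we have for $\sigma>1$
\begin{equation}\label{dyadic}
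(s-1)^2Z_{a,b}(s;\bd)=(1+|t|)^2\sum_{M,N}(MN)^{-\sigma}S(t).
\end{equation}

\begin{prop}\label{boxes}
Let $|\sigma|\le3$, $T\ge1$, and $P=MN\le(TR)^2$. Then
$$\mathcal I:=\frac1T\int_{-T}^T\sum_\bd|S(t)|^2dt\ll(TR)^\epsilon P\min\left(1+\frac{P^{1/2}}R,\ P^{3/10}\right).$$
\end{prop}

\begin{proof}
We use the notation \eqref{parameters} and omit factors $(TR)^\epsilon$. The hypothesis says that $\Theta\le K$. By reciprocity we may assume $M\ge N$. We first prove three bounds.

Lemma \ref{quadratic}, with the longer variable in the inner sum, gives
\begin{equation}\label{first}
\mathcal I\ll P(1+N/R)=P(1+H\Theta E^{-1/2}).
\end{equation}
This contains the first bound in the proposition.

Next, express the sum over $m$ by Mellin inversion. There is no pole, because of our choice of $U_t$. Move the line far to the left and apply the functional equation of Lemma \ref{one_var}. The dual terms with $m>M^*=(TR)^\epsilon D_1^2NT/M$ are negligible. For the others, move back to $\re u=1/2$. Up to a negligible error, $|S(t)|$ is then bounded by a constant times
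$$M^{1/2}\sum_\psi\int_\R\bigg|\sum_{\substack{m\le M^*\text{ odd}\\d_1\mid m}}\frac{\psi(m)}{m^{1/2-i(t+v)}}\sum_{\substack{n\equiv b\,(8)\\d_2\mid n}}\frac{\lambda(m,n)}{n^{i(2t+v)}}U_t\Big(\frac nN\Big)\bigg|\frac{dv}{(1+|v|)^{10}}.$$
Split $m$ into dyadic ranges, and apply Lemma \ref{quadratic} with $2t+v$ as the variable of integration. Since $N\le P^{1/2}\le RT$, we get
\begin{equation}\label{second}
\mathcal I\ll P(1+M^*/R)\ll P(1+HKR/E).
\end{equation}

For the last bound, note that $S(t)$ is a combination, with bounded coefficients, of four sums whose weights do not depend on $t$. Each is a Dirichlet polynomial of length $O(P/R)$ in the variable $mn/(d_1d_2)$. By the divisor bound and \eqref{diagonal}, the squares of its coefficients sum to $O(P/R)$. The mean value theorem \cite[Theorem 9.1]{IK} gives
\begin{equation}\label{third}
\mathcal I\ll P\Big(1+\frac P{RT}\Big)=P(1+HR\Theta^2/K).
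\end{equation}

One of \eqref{first}, \eqref{second}, and \eqref{third} gives $\mathcal I\ll PH$ unless $E<\Theta^2$, $E<KR$, and $K<R\Theta^2$. In that case \eqref{range} holds. We then apply Proposition \ref{correlation} to each of the four sums and each of the $O(R)$ pairs $\bd$.
\end{proof}

\subsection{The Approximate Functional Equation}
Fix a small $\eta>0$, and let $\frac12+\eta\le\sigma\le2$ and $|t|\le T$. Put $Y=(TR)^2$ and $\Pi(s)=s^2(s-1)^2(s-\frac34)$. By Lemma \ref{two_var},
$$\Pi(s)Z_{a,b}(s;\bd)=\frac1{2\pi i}\left(\int_{(3)}-\int_{(-3)}\right)\Pi(s+u)Z_{a,b}(s+u;\bd)Y^ue^{u^2}\frac{du}u.$$
In the first integral, insert \eqref{dyadic}. In the second, apply \eqref{long_fe} and insert \eqref{dyadic} at the point $1-s-u$; the factor $s^2$ in $\Pi$ is there for this purpose. The terms with $MN>Y^{1+\epsilon}$ contribute $O((1+|t|)^5Y^{-10})$, as one sees by moving the two lines far to the right and to the left. For the other terms, move the lines to $\re u=\epsilon$ and $\re(s+u)=1/2$. No poles are crossed. On the second line, the factor $Y^{1/2-\sigma}(MN)^{-1/2}$ is $O(Y^{2\epsilon}(MN)^{-\sigma})$.

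Truncate at $|\mathrm{Im}\,u|\le Y^\epsilon$, use Cauchy's inequality, and apply Proposition \ref{boxes} with $2TY^\epsilon$ in place of $T$. Since $S(t)=0$ unless $MN\gg R$, we obtain
$$\frac1T\int_{-T}^T\sum_\bd\frac{|\Pi(s)Z_{a,b}(s;\bd)|^2}{(1+|t|)^{10}}dt\ll Y^\epsilon\max_{R\ll P\ll Y}P^{1-2\sigma}\min\left(1+\frac{P^{1/2}}R,\ P^{3/10}\right)+Y^{-10}.$$
The right side is always $O(Y^\epsilon R^{-2\eta}(1+T^{3-4\sigma}))$. If $\sigma\ge\frac{13}{20}+\eta$, it is $O(Y^\epsilon R^{-2\eta})$. Summing over dyadic $D_1,D_2$ gives the two bounds in Theorem \ref{mean_square}.

These estimates are uniform in $\sigma$, and the value of a holomorphic function is bounded by its mean square over a disc. This gives the polynomial growth and the locally uniform convergence. By the maximum principle, $\sum|(s-1)(s-\frac34)Z_{a,b}(s;\bd)|^2$, taken over all reduced pairs, converges locally uniformly throughout $\sigma>1/2$.\qed

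\section{Proving Theorems \ref{main_thm} and \ref{average_thm}}

By Lemma \ref{sieve} and the inequality $2|xy|\le|x|^2+|y|^2$, the right side of \eqref{the_sum} is $O(\|Z(s)\|^2)$. By Section 5, it converges locally uniformly in $\sigma>1/2$ after multiplication by $(s-1)^2(s-\frac34)^2$. Together with \eqref{fields_homs} and \eqref{klein}, this continues $\Phi$ to $\sigma>1/2$, with polynomial growth and with poles of order at most two at $1$ and $3/4$. The mean square of $\zeta$ is bounded on each line $\sigma>1/2$, so Theorem \ref{mean_square} gives
\begin{equation}\label{phi_bound}
\int_{T\le|t|\le2T}|\Phi(\sigma+it)|\,dt\ll\begin{cases}T^{1+\epsilon}&\text{if }13/20<\sigma\le2,\\T^{4-4\sigma+\epsilon}&\text{if }1/2<\sigma\le13/20.\end{cases}
\end{equation}
Let $M(x)$ be the sum of the residues of $\Phi(s)x^s/s$ at $1$ and $3/4$. Shifting the contour in Perron's formula, we find for $1/2<\sigma<3/4$ that
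$$\Delta(X):=\int_0^X\big(N_{D_4}(x)-M(x)\big)dx=\frac1{2\pi i}\int_{(\sigma)}\Phi(s)\frac{X^{s+1}}{s(s+1)}ds.$$
The integral converges absolutely by \eqref{phi_bound}. Taking $\sigma=\frac12+\epsilon$ proves the estimate in Theorem \ref{average_thm}.

Now take $\sigma=\frac{13}{20}+\epsilon$. For $X\ge2$ we have
$$\frac{(X\pm1)^{s+1}-X^{s+1}}{s(s+1)}\ll X^\sigma\min\left(\frac1{|s|},\frac X{|s|^2}\right),$$
so \eqref{phi_bound} gives $\Delta(X\pm1)-\Delta(X)\ll X^{13/20+2\epsilon}$. Since $N_{D_4}$ is non-decreasing and $M'(x)\ll\log X$ for $|x-X|\le1$, it follows that
$$N_{D_4}(X)=M(X)+O(X^{13/20+2\epsilon}).$$
The coefficient of $X\log X$ must be $c_1$, by \cite{ASVW}. It remains to compute $c_3$.

\subsection{The Pole at $3/4$}
In this subsection, all Hilbert symbols are over $\Q_2$, and $A,B,\delta$ denote classes in $\Q_2^\times/\Q_2^{\times2}$. The number $\gamma_2(3/4,D)$ depends only on the class $\delta$ of $D$, and we call it $\gamma(\delta)$. Thus
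$$\gamma(1)=\frac{1-2^{-3/4}}{1-2^{-1/4}},\qquad\gamma(5)=\frac{1+2^{-3/4}}{1+2^{-1/4}},\qquad\gamma(-1)=\gamma(-5)=2^{-1/2},$$
and $\gamma(\delta)=2^{-3/4}$ for the other four classes. The values of $\gamma_\infty(3/4,D)$ for positive and negative $D$ are
$$\gamma_+=\pi^{1/4}\frac{\Gamma(1/8)}{\Gamma(3/8)},\qquad\gamma_-=(\sqrt2-1)\gamma_+.$$
As $\psi$ varies, $D$ runs through the classes $\iota b$ with $\iota\in\{\pm1,\pm2\}$, where $D$ has the sign of $\iota$ and $\psi(a)=(a,\iota b)_2$. By \eqref{residue}, \eqref{the_sum}, and \eqref{euler},
$$\lim_{s\to3/4}(s-\tfrac34)^2\cH_{D_4}(s)=\frac{\zeta^{(2)}(1/2)^2}{64^2}\,\mathcal E\,\mathcal T,$$
where
$$\mathcal T=\sum_{\alpha,\beta,\iota,\iota'}\ \sum_{a,b,a',b'}f_2(A,B;\tfrac34)(a,B)_2(\alpha,b')_2(a,\iota b)_2(a',\iota'b')_2\,\gamma(\iota b)\gamma(\iota'b')\,\gamma_{\mathrm{sgn}\,\iota}\gamma_{\mathrm{sgn}\,\iota'}.$$
Put $\delta=\iota'b'$. Summing over $a$ with $aa'$ fixed gives a factor $4$ and forces $\iota b=B\delta$. The remaining symbols multiply to $(A,\delta)_2(\alpha,\iota')_2$. Each class $A$ arises from one positive and one negative $\alpha$, and summing over these gives a factor $2$ and forces $\iota'>0$. Then $\delta$ runs once through all eight classes, and $\iota$ has the sign of $\beta$. Summing over that sign, we get $\mathcal T=8\gamma_+(\gamma_++\gamma_-)\mathfrak c=8\sqrt2\,\gamma_+^2\mathfrak c$, where
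$$\mathfrak c=\sum_{A,B}f_2(A,B;\tfrac34)\sum_\delta(A,\delta)_2\,\gamma(\delta)\gamma(B\delta).$$
By \eqref{fields_homs}, the coefficient $c_3$ is $\frac14\cdot\frac43$ times the limit above. That is,
\begin{equation}\label{c_defn}
c_3=\frac{\sqrt{2\pi}}{1536}\left(\zeta^{(2)}(1/2)\,\frac{\Gamma(1/8)}{\Gamma(3/8)}\right)^2\mathcal E\,\mathfrak c,
\end{equation}
with $\mathcal E>0$ as in \eqref{euler}.

To see that $\mathfrak c>0$, note that $\gamma(1)>\gamma(5)>2^{-1/2}>2^{-3/4}$. So $\gamma$ is a positive combination of the indicator functions of the nested subgroups
$$\{1\}\subset\{1,5\}\subset\{\pm1,\pm5\}\subset\Q_2^\times/\Q_2^{\times2}.$$
Suppose that $f_2(A,B;\frac34)\ne0$, so that $(A,B)_2=1$. For two of these subgroups $J$ and $J'$, the set $J\cap BJ'$ is empty, $J$, or $BJ'$. In each case the sum of $(A,\delta)_2$ over it is non-negative. Thus every term of $\mathfrak c$ is non-negative, and the term with $A=B=1$ is positive. As $\zeta(1/2)\ne0$, we conclude that $c_3>0$. Theorems \ref{main_thm} and \ref{average_thm} follow.\qed

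\end{document}
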